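\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textheight=8.9in, textwidth=6.85in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\Tam}{\mathrm{Tam}}
\numberwithin{equation}{section}

\begin{document}
\title{Tamagawa numbers and Lang's height conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lang conjectured that the canonical height of a point of infinite order on an elliptic curve is at least a constant multiple of the height of the curve. For every $\varepsilon>0$ we prove this inequality, with a constant depending only on $\varepsilon$, for all elliptic curves over $\Q$ outside a set that has at most $X^{\varepsilon}$ members of conductor $\leq X$. In particular, it holds for $100\%$ of elliptic curves ordered by conductor. We also prove that one \emph{absolute} constant works, over any number field and for any finite set of places $\Sigma$, for all but finitely many curves whose Tamagawa numbers outside $\Sigma$ are at most $4$. Both results come from a gap principle for small points on two non-isogenous curves.
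\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{Intro}

Lower bounds for canonical heights are easiest to prove on elliptic curves with small Tamagawa numbers $c_p:=[E(\Q_p):E_0(\Q_p)]$. Griffin, Ono and Tsai \cite{GOT} determined the distribution of $\Tam(E):=\prod_p c_p$ for curves over $\Q$ ordered by height (see \cite{ALOSV} for refinements and numerical corrections). Just over half of these curves have $\Tam(E)=1$, and they used this to bound canonical heights from below on a positive proportion of all curves. Here we study such bounds when the Tamagawa numbers are unrestricted.

For $E/\Q$, let $\Delta_E$ be the minimal discriminant and $N_E$ the conductor. Write $E(\C)\cong\C/(\Z+\tau\Z)$ with $\tau$ in the standard fundamental domain, and put
\begin{equation}\label{HeightQ}
h(E):=\log|\Delta_E|+2\pi\,\mathrm{Im}(\tau).
\end{equation}
Up to $O(1)$, this is the logarithm of the naive height of $E$. The canonical height is $\hh(P):=\frac12\lim_{n} h_W(x(nP))/n^2$, where $h_W$ is the absolute logarithmic Weil height. Lang's conjecture \cite[p.~92]{Lang}, in its usual strong form, asserts that there is a $\kappa>0$ such that
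\begin{equation}\label{LangIneq}
\hh(P)\geq \kappa\, h(E)\qquad\text{for every rational point $P$ of infinite order}
\end{equation}
on every $E/\Q$. The same is expected over each number field $K$, with $\kappa=\kappa(K)$.

Silverman \cite{Sil81} proved (\ref{LangIneq}) with $\kappa$ depending on $[K:\Q]$ and on the number of places at which $j(E)$ is not integral. Hindry and Silverman \cite{HS} proved it with $\kappa$ depending on $[K:\Q]$ and on the Szpiro ratio (see also \cite{David, Petsche, Sil10}). Looper and Yap \cite{LY} recently settled the analogue for abelian varieties over function fields of characteristic $0$. A proof over number fields was announced in the preprint \cite{Wagener}, but the later literature treats the problem as open, and we make no use of that preprint.

When curves are ordered by \emph{height}, almost all of them have bounded Szpiro ratio, and so they satisfy (\ref{LangIneq}); see Le Boudec \cite{LeBoudec} and Chan \cite{Chan} for more precise results. Ordering by \emph{conductor} is a different matter, since a curve of conductor $\leq X$ is not known to have $h(E)\ll\log X$. There are $O_\varepsilon(X^{1+\varepsilon})$ such curves \cite{DK}, and their number is expected to have order $X^{5/6}$ \cite{Watkins}. As far as we know, it has not been ruled out that most of them have large Szpiro ratio.

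Our first result does not involve the Szpiro ratio. Let $\EE(\kappa)$ be the set of isomorphism classes of $E/\Q$ for which (\ref{LangIneq}) fails. We define the \emph{Tamagawa radical} of $E$ by
\begin{equation}
R(E):=\prod_{c_p\geq 5}p.
\end{equation}
It divides $N_E$, and it equals $1$ whenever $\Tam(E)=1$.

\begin{theorem}\label{Main}
For every $\varepsilon>0$ there is an effectively computable $\kappa=\kappa(\varepsilon)>0$ such that
$$
\sum_{E\in\EE(\kappa)}\frac{1}{R(E)^{\varepsilon}}\leq 1.
$$
\end{theorem}

\begin{corollary}\label{Conductor}
The following are true.
\begin{enumerate}
\item For every $X\geq1$, at most $X^{\varepsilon}$ curves in $\EE(\kappa(\varepsilon))$ have $R(E)\leq X$. In particular, at most $X^{\varepsilon}$ of them have $N_E\leq X$.
\item Let $\mathcal F$ be any set of elliptic curves over $\Q$ that has $\gg X^{\delta}$ members of conductor $\leq X$ for large $X$, where $\delta>0$. Then (\ref{LangIneq}) holds with $\kappa=\kappa(\delta/2)$ for $100\%$ of the curves in $\mathcal F$, ordered by conductor.
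\end{enumerate}
\end{corollary}

\begin{example}
For odd $a>0$, the curves $y^2=x^3+ax+1$ have distinct $j$-invariants and conductor $O(a^3)$. The point $(0,1)$ has infinite order, because its double has $x$-coordinate $a^2/4\notin\Z$. So Corollary~\ref{Conductor}~(2) applies both to the set of all curves and to the set of curves of positive rank.
\end{example}

The method works uniformly over number fields. For a place $v$ of a number field $K$, let $|\cdot|_v$ extend the usual absolute value on $\Q$, and put $n_v:=[K_v:\Q_v]/[K:\Q]$. Let $E/K$ be an elliptic curve. For finite $v$, let $c_v$ be the Tamagawa number and put $w_v:=-\log|\Delta_v|_v$, where $\Delta_v$ is a minimal discriminant at $v$. For archimedean $v$, put $w_v:=2\pi\,\mathrm{Im}(\tau_v)$, with $\tau_v$ chosen as in (\ref{HeightQ}). We define
\begin{equation}
h(E):=\sum_v n_vw_v\qquad\text{and}\qquad T(E):=\{v\mid\infty\}\cup\{v\nmid\infty\ :\ c_v\geq5\}.
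\end{equation}
Isogenies are always understood to be defined over $K$.

\begin{theorem}\label{Fields}
For every $\varepsilon>0$ there is an effectively computable $\kappa>0$, depending only on $\varepsilon$, with the following property. Let $K$ be a number field, and let $\Sigma$ be a finite set of places containing the archimedean ones. Outside at most $e^{\varepsilon\#\Sigma}$ isogeny classes, every $E/K$ with $T(E)\subset\Sigma$ satisfies
$$
\hh(P)>\kappa\,h(E)-1\qquad\text{for every $P\in E(K)$ of infinite order.}
$$
\end{theorem}

\begin{corollary}\label{Absolute}
There is an absolute constant $\kappa_0>0$ such that, for every $K$ and $\Sigma$ as above, (\ref{LangIneq}) holds with $\kappa=\kappa_0$ for all but finitely many $E/K$ with $T(E)\subset\Sigma$. In particular, it holds for all but finitely many $E/K$ whose $j$-invariant is $\Sigma$-integral.
\end{corollary}

\begin{remark}
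The constants in \cite{Sil81, HS, David, Petsche} tend to $0$ as the degree grows, and as the number of bad places or the Szpiro ratio grows. Corollary~\ref{Absolute} removes this dependence at the price of finitely many exceptions, much as Roth's theorem does for Liouville's exponent. As in Roth's theorem, we bound the number of exceptions but not their heights. We do not prove Lang's conjecture itself. The argument compares curves that share places of bad reduction, and it cannot exclude a sparse sequence of counterexamples with disjoint sets of bad primes.
\end{remark}

We now state the gap principle behind these results. A finite place in $T(E)$ has split multiplicative reduction. Therefore, for each $v\in T(E)$ we can fix a uniformization of $E$ by $K_v^{\times}/q^{\Z}$ (or by $\C^{\times}/q^{\Z}$ if $v\mid\infty$) with $-\log|q|_v=w_v$. If $P\in E(K)$ corresponds to $z$, we let
$$
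t_v(P):=\frac{\log|z|_v}{\log|q|_v}\in\R/\Z.
$$
This is a homomorphism, and for finite $v$ it records the image of $P$ in the component group $\frac1{c_v}\Z/\Z$. For $v\notin T(E)$ we let $t_v:=0$. We write $\|\cdot\|$ for the distance to the nearest integer, and we put
$$
E^*(K):=\{P\in E(K) : P\in E_0(K_v)\text{ for all }v\notin T(E)\},\qquad \rho_v(E):=\frac{n_vw_v}{h(E)}.
$$
Note that $12E(K)\subset E^*(K)$ and $\sum_v\rho_v(E)=1$.

\begin{definition}
Let $d$ be a positive integer. A pair $(E,P)$ is {\bf $d$-small} if $P\in E^*(K)$ has infinite order, $h(E)\geq d$, and $\hh(P)\leq h(E)/d^5$.
\end{definition}

\begin{theorem}\label{Gap}
There is an effectively computable absolute constant $C\geq 1$ for which the following are true over every number field.
\begin{enumerate}
\item If $(E,P)$ is $d$-small and $v\in T(E)$, then $\rho_v(E)+\sum_{u\notin T(E)}\rho_u(E)\leq C/d$.
\item Suppose that $(E,P)$ and $(E',P')$ are $d$-small, and that $E$ and $E'$ are not isogenous. If $S$ is a finite set of places with $\|t_v(P)-t_v(P')\|\leq 1/(1500d^2)$ for all $v\in S$, then
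$$
\sum_{v\in S}\min\{\rho_v(E),\rho_v(E')\}\leq \frac{C}{d}.
$$
\end{enumerate}
\end{theorem}

Part (1) is a standard kind of estimate (compare \cite{HS, BP}). The new statement is part (2), which makes no assumption on the relative sizes of $h(E)$ and $h(E')$. It has the following consequence, in which the Tamagawa numbers are arbitrary.

\begin{corollary}\label{Share}
There is an absolute constant $\kappa_1>0$ such that, for every number field $K$, finite set of places $\Sigma$ and $0<\eta\leq1$, inequality (\ref{LangIneq}) holds with $\kappa=\kappa_1\eta^5$ for all but finitely many $E/K$ with $\sum_{v\in\Sigma}\rho_v(E)\geq\eta$.
\end{corollary}

Several of our ingredients are borrowed. Playing the equidistribution of small points against the structure of component groups goes back to Hindry and Silverman \cite{HS}; it was developed by Baker and Petsche \cite{BP}, and in determinant form by Looper and Yap \cite{LY}. DeMarco, Krieger and Ye \cite{DKY} compare two elliptic curves through their $x$-lines, for a different purpose. Unbalanced degrees and the resultant in our zero estimate come from the Thue--Siegel--Dyson method, and the sorting of solutions into classes follows the usual proofs of quantitative versions of Roth's theorem. What we add is to apply these ideas to the product of \emph{two} potential counterexamples.

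Section~\ref{Determinants} contains the local estimates, a determinant inequality, and a zero estimate. We combine them in Section~\ref{GapProof} to prove Theorem~\ref{Gap}. In Section~\ref{EulerProof} we bound a sum over counterexamples by an Euler product, which gives Theorems~\ref{Main} and \ref{Fields}. The corollaries are proved in Section~\ref{CorollaryProof}.

\section{Local heights and determinants}\label{Determinants}

We fix a Weierstrass equation over $K$ for each curve, with coordinate $x$ and discriminant $\Delta$. Let $\lambda_v$ be the N\'eron local height as normalized in \cite[Ch.~VI]{SilvermanAdvanced}. It is even and independent of the equation, and by \cite[Theorem VI.2.1]{SilvermanAdvanced} we have
\begin{equation}\label{LocalSum}
\hh(P)=\sum_v n_v\lambda_v(P)\qquad(P\neq\mathcal O).
\end{equation}
Let $\delta_v:=1$ if $v\mid\infty$ and $\delta_v:=0$ otherwise, so that $\sum_vn_v\delta_v=1$. The constants $C_0$ and $C_1$ below are absolute and effectively computable.

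\subsection{Local estimates}

\begin{lemma}\label{Local}
For each place $v$ there is an $r_v\in\overline{K}_v$ such that, for all $\mathcal O\neq P\in E^*(K)$ and with $t:=\|t_v(P)\|$, we have
\begin{align}
0&\leq 2\lambda_v(P)-w_v\left(t^2-t+\tfrac16\right)+C_0\delta_v,\label{LocalA}\\
\log|x(P)-r_v|_v-\tfrac16\log|\Delta|_v&\leq 2\lambda_v(P)-w_vt^2+C_0\delta_v.\label{LocalB}
\end{align}
\end{lemma}

\begin{proof}
Suppose that $x=u^2X+r$, where $X$ is the coordinate on another model, with discriminant $\Delta'$. Then $\Delta=u^{12}\Delta'$. So with $r_v:=r$, the left side of (\ref{LocalB}) equals $\log|X(P)|_v-\frac16\log|\Delta'|_v$. We choose the model according to the place.

\smallskip\noindent
{\bf Case 1} ($v\notin T(E)$). We use a minimal model at $v$, so that $\log|\Delta'|_v=-w_v$. Here $t=0$. Since $P\in E_0(K_v)$, Theorem VI.4.1 of \cite{SilvermanAdvanced} gives
$$
2\lambda_v(P)=\log\max\{1,|X(P)|_v\}+\tfrac16w_v.
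$$
Both inequalities follow.

\smallskip\noindent
{\bf Case 2} ($v\in T(E)$ finite). We use the Tate curve. After replacing $P$ by $-P$ if necessary, $P$ corresponds to a $z\neq1$ with $|z|_v=|q|_v^{\,t}$, and so $|q|_v^{1/2}\leq|z|_v\leq1$. By \cite[V.3 and Theorem VI.4.2]{SilvermanAdvanced}, we have $\Delta'=q\prod_{n\geq1}(1-q^n)^{24}$ and
\begin{align*}
X(P)&=\frac{z}{(1-z)^2}+\sum_{n\geq1}\left(\frac{q^nz}{(1-q^nz)^2}+\frac{q^nz^{-1}}{(1-q^nz^{-1})^2}-\frac{2q^n}{(1-q^n)^2}\right),\\
2\lambda_v(P)&=w_v\left(t^2-t+\tfrac16\right)-2\log|1-z|_v-2\sum_{n\geq1}\log|(1-q^nz)(1-q^nz^{-1})|_v.
\end{align*}
Each of $q^nz$, $q^nz^{-1}$ and $q^n$ has absolute value at most $|q|_v^{n-1}|z|_v$, and also at most $|q|_v^{n-1/2}$. Therefore, we obtain
\begin{equation}\label{Four}
\begin{aligned}
\log|1-z|_v&\leq0, &\qquad \log|X(P)|_v&\leq-tw_v-2\log|1-z|_v,\\
\log|\Delta'|_v&=-w_v, & 2\lambda_v(P)&=w_v\left(t^2-t+\tfrac16\right)-2\log|1-z|_v.
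\end{aligned}
\end{equation}
These four relations imply (\ref{LocalA}) and (\ref{LocalB}).

\smallskip\noindent
{\bf Case 3} ($v\mid\infty$). The same formulas for $\Delta'$, $X$ and $\lambda_v$ hold over $\C$ by \cite[V.1 and Theorem VI.3.4]{SilvermanAdvanced}. We have $|q|_v\leq e^{-\pi\sqrt3}$ and $|1-z|_v\leq2$. Hence each relation in (\ref{Four}) holds up to an additive absolute constant.
\end{proof}

\subsection{A determinant inequality}

Let $E_1,\dots,E_g$ be elliptic curves over $K$, and let $d_j$ and $L_j$ be positive integers. We will use $g=1$ and $g=2$. Let $V$ be the space of polynomials in $K[X_1,\dots,X_g]$ with degree at most $d_j$ in $X_j$, and put $N:=\dim V=\prod_j(d_j+1)$. A \emph{row} is a tuple $(P_1,\ell_1,\dots,P_g,\ell_g)$ with $\mathcal O\neq P_j\in E_j^*(K)$ and $0\leq\ell_j<L_j$. It defines the linear functional
$$
F\longmapsto\frac{1}{\ell_1!\cdots\ell_g!}\,\frac{\partial^{\ell_1+\dots+\ell_g}F}{\partial X_1^{\ell_1}\cdots\partial X_g^{\ell_g}}\bigl(x(P_1),\dots,x(P_g)\bigr)
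$$
on $V$. Given a set $\mathcal R$ of $N$ rows and a place $v$, we define
\begin{equation}\label{Gv}
G_v:=\min\ \frac1N\sum_{\mathcal R}\ \sum_{j=1}^g d_j\,w_v(E_j)\left(\|t_v(P_j)\|-\frac{k_j}{2d_j}\right)^2\ \geq 0.
\end{equation}
The minimum is over all bijections that assign to each row a tuple $(k_1,\dots,k_g)\in\prod_j\{0,\dots,d_j\}$. Thus $G_v$ measures how far the rows are from being equidistributed at $v$.

\begin{lemma}\label{Det}
Suppose that the functionals of the rows in $\mathcal R$ are linearly independent, and that $\hh(P_j)\leq H_j$ in every row. Then we have
$$
\sum_vn_vG_v\leq\sum_{j=1}^g\left(2d_jH_j+\tfrac13L_j\,h(E_j)+C_1d_j\right).
$$
\end{lemma}

\begin{proof}
Let $D\in K^{\times}$ be the determinant of these functionals on the monomial basis of $V$. Fix $v$. Passing to the basis $\prod_j(X_j-r_v(E_j))^{i_j}$ is a unitriangular change, and so it does not alter $D$. Each entry of the new matrix is a product over $j$ of factors
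$$
\binom{i}{\ell}(x(P)-r_v)^{i-\ell},
$$
where we have suppressed the index $j$. Such a factor is zero unless $i\geq\ell$. In that case put $k:=d-i$ and $t:=\|t_v(P)\|\leq\frac12$. We add $i-\ell$ times (\ref{LocalB}) to $k+\ell$ times (\ref{LocalA}), and we use $\log|\binom i\ell|_v\leq d\delta_v$. This shows that $\log|\cdot|_v$ of the factor is at most
$$
\frac{i-\ell}{6}\log|\Delta|_v+2d\lambda_v(P)+(C_0+1)d\delta_v-w_v\left(dt^2-(k+\ell)\left(t-\tfrac16\right)\right).
$$
Completing the square gives
$$
dt^2-(k+\ell)\left(t-\tfrac16\right)\geq d\left(t-\frac{k}{2d}\right)^2+\left(\frac k6-\frac{k^2}{4d}\right)-\frac{L-1}{3}.
$$

A term in the expansion of $D$ corresponds to a bijection as in (\ref{Gv}). For every bijection, each $k_j$ is uniformly distributed on $\{0,\dots,d_j\}$ as the row varies. So the average of $k/6-k^2/(4d)$ over the rows is
$$
\frac{d}{12}-\frac{2d+1}{24}=-\frac1{24}.
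$$
Moreover, the average $\mu_j$ of $(i_j-\ell_j)/6$ depends neither on the bijection nor on $v$. There are $N!$ terms, and $\frac1N\log N!\leq\log N\leq\sum_jd_j$. With $C_1:=C_0+2$, we conclude that
$$
\frac1N\log|D|_v\leq-G_v+\sum_{j=1}^g\left(\mu_j\log|\Delta(E_j)|_v+\frac{2d_j}{N}\sum_{\mathcal R}\lambda_v(P_j)+\frac{L_j}{3}w_v(E_j)+C_1d_j\delta_v\right).
$$
Now multiply by $n_v$ and sum over $v$. The terms involving $D$ and $\Delta(E_j)$ vanish by the product formula, and (\ref{LocalSum}) gives the lemma.
\end{proof}

\subsection{A zero estimate}

The next lemma supplies independent rows on a product of two curves.

\begin{lemma}\label{Zero}
Let $E/K$ and $E'/K$ be non-isogenous, and let $P\in E(K)$ and $P'\in E'(K)$ have infinite order. Let $d,L\geq1$ be integers, and put $M:=36d^2$, $x_n:=x(nP)$ and $y_n:=x(nP')$. Suppose that $F\in\C[X,Y]$ has $\deg_XF\leq Ld$ and $\deg_YF\leq d$. If $F(X,y_n)$ vanishes to order at least $L$ at $X=x_n$ for all $1\leq n\leq M$, then $F=0$.
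\end{lemma}

\begin{proof}
The $x_n$ are distinct, and so are the $y_n$. Put $Q:=(P,P')$. We first note that for $m\neq0$ the group $\Z mQ$ is Zariski dense in $E\times E'$. Otherwise the identity component of its closure would be an elliptic curve over $K$ containing a nonzero multiple of $Q$. Its two projections would then be isogenies onto $E$ and $E'$.

Let $f\in\C[X,Y]$ be irreducible, with $a:=\deg_Xf\geq1$ and $b:=\deg_Yf$. No $f(X,y_n)$ is identically zero, and we let $e_n$ be its order at $x_n$. We claim that
\begin{equation}\label{Claim}
\sum_{n=1}^Me_n\leq 2ab+4+4\sqrt{abM}.
\end{equation}

The resultant of $f$ and $\partial f/\partial X$ with respect to $X$ is a nonzero polynomial in $Y$ of degree at most $(2a-1)b$. At $Y=y_n$, both polynomials are divisible by $(X-x_n)^{e_n-1}$ if $e_n\geq1$. So the Sylvester matrix has corank at least $e_n-1$ there, and the resultant vanishes to at least that order. Hence $\sum_n\max\{e_n-1,0\}\leq2ab$.

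It remains to count the $n$ with $e_n\geq1$. Pull back the curve $f=0$ under the degree $4$ map $E\times E'\to\mathbb P^1\times\mathbb P^1$ given by the two $x$-coordinates. The preimage has at most $4$ irreducible components $Z$. Their intersection numbers $\alpha_Z:=Z\cdot(E\times\mathrm{pt})$ and $\beta_Z:=Z\cdot(\mathrm{pt}\times E')$ satisfy $\sum\alpha_Z\leq2a$ and $\sum\beta_Z\leq2b$.

For $m\neq0$ we have $Z+mQ\neq Z$, since the stabilizer of $Z$ is a proper closed subgroup. Therefore, these two curves meet in at most $Z^2$ points, and $Z^2\leq2\alpha_Z\beta_Z$ by the Castelnuovo--Severi inequality \cite[Exercise V.1.9]{Hartshorne}. Suppose that $Z$ contains $s$ of the points $Q,2Q,\dots,MQ$. If $nQ$ and $(n-m)Q$ are two of them, then $nQ\in Z\cap(Z+mQ)$. Summing over $1\leq m<M$ gives $\binom s2\leq2\alpha_Z\beta_ZM$, and so $s\leq1+2\sqrt{\alpha_Z\beta_ZM}$. By Cauchy--Schwarz, at most $4+4\sqrt{abM}$ values of $n$ have $e_n\geq1$. This proves (\ref{Claim}).

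Now suppose that $F\neq0$, and factor it into irreducibles, repeated according to multiplicity. The factors that do not involve $X$ vanish at no more than $d$ of the $y_n$. The other factors have bidegrees $(a_k,b_k)$ with $\sum a_k\leq Ld$ and $\sum b_k\leq d$, and there are at most $Ld$ of them. Summing (\ref{Claim}) over these factors gives
$$
35Ld^2\leq(M-d)L\leq2Ld^2+4Ld+4\sqrt{Ld^2M}\leq30Ld^2,
$$
which is a contradiction.
\end{proof}

\section{Proofs}\label{Proofs}

\subsection{Proof of Theorem~\ref{Gap}}\label{GapProof}

We will use the following fact. If $k$ is uniformly distributed on $\{0,\dots,m\}$, then $k/(2m)$ has variance
\begin{equation}\label{Variance}
\frac{m+2}{48m}\geq\frac1{48}.
\end{equation}

We first prove (1). Among $P,2P,\dots,(8d+1)P$ there are $d+1$ points for which $\|t_v(\cdot)\|$ lies in a common interval of length $1/16$. Their $x$-coordinates are distinct. So they give independent rows in Lemma~\ref{Det}, with $g=1$, $d_1=d$ and $L_1=1$.

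Let $u$ be either $v$ or a place outside $T(E)$. Then the $d+1$ values of $\|t_u(\cdot)\|$ lie within $1/32$ of a single number. By (\ref{Variance}) and the triangle inequality in $\ell^2$, we have
$$
G_u\geq dw_u\left(\frac1{\sqrt{48}}-\frac1{32}\right)^2\geq\frac{dw_u}{80}.
$$
Since $(E,P)$ is $d$-small, Lemma~\ref{Det} gives
$$
\frac{d\,h(E)}{80}\Big(\rho_v(E)+\sum_{u\notin T(E)}\rho_u(E)\Big)\leq2d(9d)^2\frac{h(E)}{d^5}+\frac{h(E)}3+C_1d\leq(163+C_1)h(E).
$$

We now prove (2). Put $h:=h(E)$ and $h':=h(E')$. By symmetry, we may assume that $h\leq h'$. Let $L:=\lceil h'/h\rceil$, so that
\begin{equation}\label{Balance}
h'\leq Lh\leq2h'.
\end{equation}
We apply Lemma~\ref{Det} to $E$ and $E'$, with $(d_1,L_1):=(Ld,L)$ and $(d_2,L_2):=(d,1)$. By Lemma~\ref{Zero}, the rows $(nP,\ell,nP',0)$ with $1\leq n\leq36d^2$ and $0\leq\ell<L$ span the dual of $V$. We choose $N$ of them that are independent. We may take $H_1:=1296h/d$ and $H_2:=1296h'/d$. Using (\ref{Balance}) and $d\leq h\leq h'$, we obtain
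\begin{equation}\label{Upper}
\sum_vn_vG_v\leq2592(Lh+h')+\tfrac13(Lh+h')+C_1(Ld+d)\leq(7777+3C_1)h'.
\end{equation}

Let $v\in S$, and put $\rho:=\min\{\rho_v(E),\rho_v(E')\}$. By (\ref{Balance}), both $n_vd_1w_v(E)$ and $n_vd_2w_v(E')$ are at least $dh'\rho$. In each row, the numbers $t:=\|t_v(nP)\|$ and $t':=\|t_v(nP')\|$ satisfy $|t-t'|\leq36/1500<1/40$.

Fix a bijection in (\ref{Gv}), and write $y:=k_1/(2d_1)$ and $y':=k_2/(2d_2)$. As the row varies, $y$ and $y'$ are independent. So by (\ref{Variance}), the average of $(y-y')^2$ is at least $1/24$. We also have
$$
(t-y)^2+(t'-y')^2\geq\tfrac12\bigl((y-y')-(t-t')\bigr)^2.
$$
The triangle inequality in $\ell^2$ now gives
$$
n_vG_v\geq\frac{dh'\rho}{2}\left(\frac1{\sqrt{24}}-\frac1{40}\right)^2\geq\frac{dh'\rho}{64}.
$$
We sum this over $v\in S$ and compare with (\ref{Upper}). Both parts of the theorem follow with $C:=80(7777+3C_1)$. \qed

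\subsection{An Euler product and the proof of Theorems~\ref{Main} and \ref{Fields}}\label{EulerProof}

Theorem~\ref{Gap} shows that a counterexample to Lang's inequality is determined, up to isogeny, by coarse data at a small fraction of the places in $T(E)$. The following lemma makes this quantitative.

\begin{lemma}\label{Euler}
There is an effectively computable absolute constant $A$ with the following property. Let $K$ be a number field, let $B\geq1$ be an integer, and let $0\leq\theta_v\leq1$ for each place $v$. Let $\EE$ be a set of pairwise non-isogenous curves over $K$, each having a $K$-rational point $P$ of infinite order with
\begin{equation}\label{Exceptional}
\hh(P)\leq\frac{h(E)}{AB^5}-1.
\end{equation}
Then we have
$$
\sum_{E\in\EE}\ \prod_{v\in T(E)}\theta_v\ \leq\ \prod_v\left(1+AB^2\theta_v^B\right)-1.
$$
\end{lemma}

\begin{proof}
Put $\eta:=1/(10B)$ and $d:=\lceil C/\eta\rceil\leq 11CB$. We choose $A$ so that $144d^5\leq AB^5$ and $48000d^2\leq AB^2$ for all $B$. For each $E\in\EE$, fix a point $P$ satisfying (\ref{Exceptional}). Then $h(E)\geq AB^5\geq d$, and $(E,12P)$ is $d$-small.

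By Theorem~\ref{Gap}~(1), each $\rho_v(E)$ is at most $\eta$, and $\sum_{v\in T(E)}\rho_v(E)\geq1-\eta$. Since $4\eta B\leq1-\eta$, we can greedily select $B$ disjoint subsets $S\subset T(E)$, each satisfying
\begin{equation}\label{Block}
3\eta\leq\sum_{v\in S}\rho_v(E)<4\eta.
\end{equation}
Let $S(E)$ be one of these subsets for which $\prod_{v\in S}\theta_v$ is largest. Then
\begin{equation}\label{Power}
\prod_{v\in T(E)}\theta_v\leq\prod_{v\in S(E)}\theta_v^B.
\end{equation}

Divide $\R/\Z$ into $1500d^2$ intervals of equal length, and put $k:=\#S(E)\geq1$. The \emph{label} of $E$ consists of the set $S(E)$ together with the following data for each $v\in S(E)$:
\begin{enumerate}
\item the interval that contains $t_v(12P)$;
\item the integer $m_v:=\lfloor k\rho_v(E)/\eta\rfloor$.
\end{enumerate}
By (\ref{Block}) we have $\sum m_v\leq4k$, so there are at most $\binom{5k}{k}\leq32^k$ possibilities for the $m_v$. Hence at most $(48000d^2)^k\leq(AB^2)^k$ labels have a given set $S$ of size $k$.

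Suppose that two different curves $E,E'\in\EE$ have the same label, with common set $S$. For $v\in S$ we have
$$
\min\{\rho_v(E),\rho_v(E')\}\geq\frac{m_v\eta}{k}>\rho_v(E)-\frac{\eta}{k}.
$$
By (\ref{Block}), the sum of these minima exceeds $2\eta$. But Theorem~\ref{Gap}~(2) bounds it by $C/d\leq\eta$. Therefore, different curves have different labels, and (\ref{Power}) gives
$$
\sum_{E\in\EE}\ \prod_{v\in T(E)}\theta_v\leq\sum_{S\neq\emptyset}\ \prod_{v\in S}AB^2\theta_v^B,
$$
where $S$ runs over finite sets of places. This is the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
We may assume that $\varepsilon\leq1$. Choose an integer $B\geq2/\varepsilon$ with $AB^2\,2^{2-\varepsilon B}\leq1/20$. We take $K=\Q$, $\theta_p:=p^{-\varepsilon}$ and $\theta_\infty:=2^{-\varepsilon}$. Then $\prod_{v\in T(E)}\theta_v=(2R(E))^{-\varepsilon}$, and
$$
\sum_v\theta_v^B\leq2^{2-\varepsilon B}\Big(\frac14+\sum_p\frac1{p^2}\Big)\leq2^{2-\varepsilon B}.
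$$
So the upper bound in Lemma~\ref{Euler} is at most $e^{1/20}-1<1/16$.

Let $\EE'$ be the set of all $E/\Q$ having a point of infinite order that satisfies (\ref{Exceptional}). From each isogeny class that meets $\EE'$, choose a member of $\EE'$ with $R(E)$ minimal. An isogeny class over $\Q$ contains at most $8$ curves \cite{Kenku}. Therefore, Lemma~\ref{Euler} gives
$$
\sum_{E\in\EE'}R(E)^{-\varepsilon}\leq8\cdot2^{\varepsilon}\cdot\frac1{16}\leq1.
$$

If $\kappa\leq1/(2AB^5)$, then every $E\in\EE(\kappa)$ with $h(E)\geq2AB^5$ lies in $\EE'$. The curves with $h(E)<2AB^5$ have bounded $\Delta_E$ and bounded $|j(E)|$, so they form a finite computable set. On each of them the points with $\hh(P)\leq1$ can be listed. We can therefore decrease $\kappa$ effectively until none of these curves lies in $\EE(\kappa)$. Then $\EE(\kappa)\subset\EE'$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Fields}]
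Choose $B$ with $AB^2e^{-\varepsilon B/2}\leq\varepsilon/2$, and put $\kappa:=1/(AB^5)$. Let $\EE$ be a set of pairwise non-isogenous curves with $T(E)\subset\Sigma$ for which the stated inequality fails. We apply Lemma~\ref{Euler} with $\theta_v:=e^{-\varepsilon/2}$ for $v\in\Sigma$ and $\theta_v:=0$ otherwise. This gives
$$
\#\EE\cdot e^{-\varepsilon\#\Sigma/2}\leq\left(1+\frac{\varepsilon}{2}\right)^{\#\Sigma}\leq e^{\varepsilon\#\Sigma/2},
$$
and so $\#\EE\leq e^{\varepsilon\#\Sigma}$.
\end{proof}

\subsection{Proof of Corollaries~\ref{Conductor}, \ref{Absolute} and \ref{Share}}\label{CorollaryProof}

We use Shafarevich's theorem \cite[Theorem IX.6.1]{SilvermanFirstBook}: only finitely many $E/K$ have good reduction outside a given finite set of places. It implies that isogeny classes over $K$ are finite, and that only finitely many $E/K$ have $h(E)$ below a given bound.

\begin{proof}[Proof of Corollary~\ref{Conductor}]
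Each curve in $\EE(\kappa(\varepsilon))$ with $R(E)\leq X$ contributes at least $X^{-\varepsilon}$ to the sum in Theorem~\ref{Main}. Since $R(E)\leq N_E$, this proves (1). Taking $\varepsilon=\delta/2$ proves (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Absolute}]
Let $\kappa$ be given by Theorem~\ref{Fields} with $\varepsilon=1$, and put $\kappa_0:=\kappa/2$. If $h(E)\geq2/\kappa$, then $\kappa h(E)-1\geq\kappa_0h(E)$. So each exception either has $h(E)<2/\kappa$ or lies in one of finitely many isogeny classes. For the last assertion, note that $j(E)$ is not integral at any finite place in $T(E)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Share}]
Put $d:=\lceil4C/\eta\rceil\leq5C/\eta$ and $\kappa_1:=1/(144(5C)^5)$. Suppose that there are infinitely many exceptions. Then there are infinitely many $d$-small pairs $(E,12P)$ with $\sum_{v\in\Sigma}\rho_v(E)\geq\eta$ and with the curves pairwise non-isogenous. The vectors $(\rho_v(E),t_v(12P))_{v\in\Sigma}$ lie in a compact space. Hence two of these pairs satisfy
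$$
\|t_v(12P)-t_v(12P')\|\leq\frac{1}{1500d^2}\qquad\text{and}\qquad|\rho_v(E)-\rho_v(E')|\leq\frac{\eta}{2\#\Sigma}
$$
for all $v\in\Sigma$. It follows that $\sum_{v\in\Sigma}\min\{\rho_v(E),\rho_v(E')\}\geq\eta/2>C/d$, which contradicts Theorem~\ref{Gap}~(2).
\end{proof}

\end{document}
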